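\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[The maximal height of bubble towers]{The maximal height of bubble towers for the Yamabe equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Linear perturbations of the Yamabe equation are known to have towers of arbitrarily many bubbles in every dimension $N\ge7$. We study towers for the Yamabe equation itself, with a fixed smooth metric. We prove that they exist exactly when $N\ge30$, and that their maximal height is $\lfloor (N-19)/4\rfloor$ if $30\le N\le51$ and $\lfloor (N-11)/4\rfloor$ if $N\ge52$. The upper bound holds at every isolated blow-up point, with no assumption on the energy, and for every sequence of solutions with bounded energy. Each admissible height is attained by a smooth metric on $\Sp^N$.
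\end{abstract}

\maketitle

\section{Introduction}

Consider a closed manifold $M$ of dimension $N\ge3$ with a $C^\infty$ metric $g$, and put
$$m:=\frac{N-2}2,\qquad p:=\frac{N+2}{N-2},\qquad \beta:=\frac{N-2}{4(N-1)},\qquad \kappa:=N(N-2).$$
The metric $u^{4/(N-2)}g$ has scalar curvature $4N(N-1)$ exactly when
\begin{equation}\label{ya}
L_gu:=-\Delta_gu+\beta R_gu=\kappa u^p,\qquad u>0\ \hbox{ in } M.
\end{equation}
By the solution of the Yamabe problem (see \cite{lp}), this equation is solvable whenever $L_g$ is positive. Schoen \cite{s} conjectured that its solutions form a compact set, unless $M$ is conformally the round sphere. Khuri, Marques and Schoen \cite{kms} proved this for $N\le24$, using the positive mass theorem. Brendle \cite{b} and Brendle and Marques \cite{bm} disproved it for $N\ge25$.

In high dimensions the problem is therefore to describe how compactness can fail. The building blocks are the euclidean bubbles
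\begin{equation}\label{bubble}
U_{\mu,y}(x):=\Big(\frac{\mu}{\mu^2+|x-y|^2}\Big)^m,\qquad \mu>0,\ y\in\R^N,
\end{equation}
all of which have the same energy $E_N:=\int_{\R^N}U_{1,0}^{p+1}$. The examples of \cite{b,bm}, and those of Marques \cite{ma} and of Gong, Li and Matos \cite{glm}, consist of one bubble. Those of Gong and Li \cite{gl} consist of many bubbles placed side by side. Here we are concerned with bubbles which form on top of each other.

\begin{definition}\label{deftower}
Let $u_n$ be a sequence of solutions of \eqref{ya}. A {\em bubble} of $u_n$ is a sequence $(\xi_n,\mu_n)\in M\times(0,\infty)$ with $\mu_n\to0$ such that
$$\mu_n^m\,u_n(\exp_{\xi_n}(\mu_nx))\to U_{1,0}\quad\hbox{in } C^2_{loc}(\R^N\setminus S)$$
for a finite set $S$. The bubble $(\xi_n',\mu_n')$ {\em lies on} $(\xi_n,\mu_n)$ if $\mu_n'=o(\mu_n)$ and $d_g(\xi_n,\xi_n')=O(\mu_n)$. A {\em tower of height $k$} is a list of $k$ bubbles, each of which lies on the preceding one.
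\end{definition}

In Schoen's terminology, $\xi_0$ is an {\em isolated blow-up point} if there are local maxima $x_n\to\xi_0$ of $u_n$ such that $u_n(x_n)\to\infty$ and $u_n\le C\,d_g(\cdot,x_n)^{-m}$ on a fixed ball around $\xi_0$. This condition allows towers, even with a number of bubbles tending to infinity. Excluding them is a central step in the proofs of compactness.

For the perturbed equation $L_gu+\epsilon u=\kappa u^p$, with $\epsilon\to0^+$, single bubbles and clusters were constructed in \cite{epv,pv}. Morabito, Pistoia and Vaira \cite{mpv} then found towers of {\em every} height in {\em every} dimension $N\ge7$, at a centre of symmetry where the Weyl tensor is not zero. Premoselli \cite{pr} obtained towers for linear perturbations on locally conformally flat manifolds. All these solutions are held in place by the perturbation. For the geometric equation \eqref{ya} they leave two questions:
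\begin{itemize}
\item[(i)] in which dimensions do towers of two or more bubbles exist?
\item[(ii)] how high can they be, and is the energy bounded at an isolated blow-up point?
\end{itemize}

We answer both questions in every dimension. Set
\begin{equation}\label{KN}
K(N):=\begin{cases}1&\hbox{if } 3\le N\le29,\\[1mm]
\big\lfloor\frac{N-19}4\big\rfloor&\hbox{if } 30\le N\le51,\\[1mm]
\big\lfloor\frac{N-11}4\big\rfloor&\hbox{if } N\ge52.\end{cases}
\end{equation}
For instance $K(30)=2$, $K(31)=3$, $K(51)=8$ and $K(52)=10$.

\begin{theorem}\label{upper}
Let $u_n$ be solutions of \eqref{ya} on a closed smooth manifold $(M,g)$ of dimension $N\ge3$.
\begin{itemize}
\item[(a)] Let $\xi_0$ be an isolated blow-up point. Along a subsequence there is a tower at $\xi_0$, of height $1\le k\le K(N)$, which carries all the energy concentrating there:
$$\lim_{r\to0}\limsup_{n\to\infty}\Big|\int_{B(\xi_0,r)}u_n^{p+1}\,dv_g-kE_N\Big|=0.$$
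\item[(b)] If $\int_Mu_n^{p+1}dv_g$ is bounded, then every tower of $u_n$ has height at most $K(N)$, whether or not the blow-up point is isolated.
\end{itemize}
\end{theorem}

The round sphere shows that the bound is attained for $N\le29$. It is attained in all other dimensions as well.

\begin{theorem}\label{exist}
Let $N\ge30$ and $1\le k\le K(N)$. Every $C^\infty$ neighbourhood of the round metric of $\Sp^N$ contains a metric $g$ for which \eqref{ya} has a sequence of solutions $u_n$ with the following properties. The sequence has exactly one blow-up point, this point is isolated and carries a tower of height $k$, and $\int u_n^{p+1}dv_g\to kE_N$.
\end{theorem}

Theorem \ref{upper} uses neither the positive mass theorem nor any hypothesis on the Weyl tensor. For $N\le24$ it follows from the analysis in \cite{kms}. For $N\ge30$, to our knowledge, neither a bound on the height nor an example of a tower was known.

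The closest earlier work is that of Han, Jiang, Wang, Xiong and Zhang \cite{h1,h2} on isolated singularities. They prove that a solution in a punctured ball satisfies $u\le C|x|^{-m}$ if $N\le29$, and that this can fail if $N\ge30$. Our threshold $30$ has the same origin as theirs, and for $25\le N\le29$ our argument is close to that of \cite{h1}. In particular, \cite{h1} already tests the equation with the dilation field and uses the sign of the convex remainder, as we do in Proposition \ref{balance}. The quadratic form $\cP$ below is the one of \cite{kms}. Its positivity in low degrees, and the role of the dimensions $30$ and $52$, are known from \cite{kms,ma,h1}; positivity for homogeneous tensors and off-centre bubbles also appears in \cite{h1}. We include proofs of these algebraic facts. Our metrics are glued from polynomial pieces as in \cite{b}, and tensors with a distinguished axis were used for single bubbles in \cite{glm}.

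Here is the reason for \eqref{KN}. At each scale, the metric in conformal normal coordinates is dominated by a few terms of its Taylor expansion, and their degrees can only increase with the scale. We show that a bubble which lies on another one needs dominant terms of at least two different degrees, all smaller than $m/2$. So each new level of a tower uses up one degree. The innermost bubble already needs degree at least $d$, where
\begin{equation}\label{dD}
d:=\begin{cases}6&\hbox{if } 30\le N\le51,\\ 4&\hbox{if } N\ge52,\end{cases}
\qquad\hbox{and}\qquad D:=\Big\lfloor\frac{N-3}4\Big\rfloor
\end{equation}
is the largest integer smaller than $m/2$. This gives $k\le D-d+2=K(N)$. To reach the bound one must spend exactly one degree per level. We do so by multiplying a tensor of degree $d$ by $k-1$ affine functions of one variable, with zeros at widely separated scales, and by placing the bubbles on the corresponding axis.

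Section \ref{sec2} introduces the quadratic forms, and Section \ref{sec3} proves Theorem \ref{upper}. The metric and the approximate solution are defined in Section \ref{sec4}, and Section \ref{sec5} proves Theorem \ref{exist}. The technical proofs are collected in the Appendix.

Two questions remain open. In our towers the distance between consecutive centres is comparable to the larger scale, while the towers of \cite{mpv} are concentric. We expect that concentric towers for \eqref{ya} are much shorter than $K(N)$ when $N$ is large. We also do not know whether the height is bounded when the energy is unbounded and the blow-up point is not isolated.

\section{The reduced energy of a polynomial metric}\label{sec2}

\subsection{Preliminaries}
We write $\jx=(1+|x|^2)^{1/2}$, and we fix a smooth radial function $0\le\zeta\le1$ which equals $1$ on $B_1$ and has support in $B_2$. By \cite{cgs}, the functions \eqref{bubble} are all the positive solutions of $-\Delta U=\kappa U^p$ in $\R^N$. Let $U$ be one of them. By \cite{be}, the kernel $\cK$ in $\mathcal D^{1,2}(\R^N)$ of
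$$\cS:=-\Delta-\kappa pU^{p-1}$$
is spanned by $Z_i:=\partial_iU$, $1\le i\le N$, and
$$Z_0:=\frac{d}{dt}\Big|_{t=1}t^{-m}U(x/t)=-mU-x\cdot\nabla U.$$
We have $\int U^pZ=0$ for $Z\in\cK$, and $Z_0/U\to m$ at infinity.

If $h$ is a trace-free symmetric tensor on $\R^N$, the metric $g=e^h$ has the euclidean volume form. The terms of order one and two in $h$ of the operator $L_g+\Delta$ are (see \cite{b})
\begin{align*}
L_1[h]u&=\partial_i(h_{ij}\partial_ju)+\beta(\partial_i\partial_jh_{ij})u,\\
L_2[h]u&=-\tfrac12\partial_i(h_{il}h_{lj}\partial_ju)+\beta\big(-\partial_i(h_{il}\partial_jh_{jl})+\tfrac12|\dv h|^2-\tfrac14|\nabla h|^2\big)u.
\end{align*}
The tensor $\partial_iU\partial_jU-\beta\partial_i\partial_j(U^2)$ is a multiple of $\delta_{ij}$. Hence $\int UL_1[h]U=0$ for every bubble, if $h$ has compact support or is a polynomial of degree less than $m$. Differentiating in the parameters of the bubble gives
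\begin{equation}\label{first}
\int ZL_1[h]U=\int UL_1[h]Z=0\qquad\hbox{for } Z\in\cK.
\end{equation}

\subsection{Two quadratic forms}
Let $H$ be a trace-free symmetric polynomial tensor of degree less than $m$. Then $L_1[H]U\in L^{2N/(N+2)}$, and by \eqref{first} there is $\psi\in\mathcal D^{1,2}$ with $\cS\psi=-L_1[H]U$. Define
$$\Phi(H;U):=-\int UL_2[H]U-\int\psi L_1[H]U,\qquad \cP(H;U):=\frac d{dt}\Big|_{t=1}\Phi\big(H;t^{-m}U(\cdot/t)\big).$$
The number $-\Phi(H;U)$ is the critical value of the functional
$$\psi\mapsto\int UL_2[H]U+2\psi L_1[H]U+|\nabla\psi|^2-\kappa pU^{p-1}\psi^2.$$
We may therefore differentiate it with $\psi$ held fixed, and we get
\begin{equation}\label{Pformula}
\cP(H;U)=\kappa p(p-1)\int U^{p-2}Z_0\psi^2-2\int UL_2[H]Z_0-2\int\psi L_1[H]Z_0.
\end{equation}
On the other hand $\Phi(H;t^{-m}U(\cdot/t))=\Phi(H(t\,\cdot);U)$. So if $H_a$ is the part of $H$ of degree $a$, and $\Phi$ also denotes the polarized form,
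\begin{equation}\label{euler}
\cP(H;U)=\sum_{a,b}(a+b)\,\Phi(H_a,H_b;U).
\end{equation}

Let $\cV_a$ be the space of trace-free symmetric polynomial tensors, homogeneous of degree $a$, with $H_{ij}x_j=0$. One has $\cV_0=\cV_1=0$. Put $\cV_{\le l}:=\bigoplus_{a\le l}\cV_a$. The following facts are proved in the Appendix.

\begin{proposition}\label{algebra}
Let $l<m$ and $0\ne H\in\cV_{\le l}$.
\begin{itemize}
\item[(i)] $\Phi(H;U)>0$ for every bubble $U$. In particular $\cP(H;U)>0$ if $H$ is homogeneous.
\item[(ii)] $\cP(H;U_{\mu,0})>0$ in each of these cases: $l\le3$; $\ l\le5$ and $N\le51$; $\ l=6$ and $27\le N\le29$.
\end{itemize}
\end{proposition}

\section{The height of a tower}\label{sec3}

In this section we pass to subsequences freely, and we often omit the index $n$.

\subsection{The balance condition for one bubble}
For a tensor $h$ on $\R^N$ let
$$\eta_h(x):=\sum_{i=0}^2\jx^i|\nabla^ih(x)|,\qquad [h]:=\sum_{j\ge0}\ \sup_{2^j\le\jx\le2^{j+1}}\eta_h(x).$$
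The next result lets us treat each bubble separately, with errors which are small at its own scale. Its proof is in the Appendix.

\begin{proposition}\label{balance}
Let $U$ be a bubble. Let $h_n$ be smooth trace-free symmetric tensors and $u_n\ge0$ be $C^2$ functions on $\R^N$, all with compact support, and put $f_n:=L_{e^{h_n}}u_n-\kappa u_n^p$. Suppose that, for some numbers $0<\omega_n\to0$ and $e_n\ge0$, the following hold.
\begin{itemize}
\item[(H1)] $[h_n]\to0$, $\ \eta_{h_n}\le C\omega_n\jx^{m/2}$, and $h_n/\omega_n$ converges in $C^2_{loc}$ to a polynomial $H$.
\item[(H2)] $u_n\to U$ in $C^2_{loc}(\R^N\setminus S)$ for a finite set $S$, and for some $A>0$ and some ball $B_R\supset S$
$$\int|f_n|U+\int_{B_R\cap\{u_n>A\}}u_n^p\le Ce_n.$$
\end{itemize}
Then
\begin{equation}\label{flux}
\int_{\{u_n\ge3U\}}u_n^p\,U\le C(\omega_n^2+e_n).
\end{equation}
If moreover $e_n=o(\omega_n^2)$, then $\cP(H;U)\le0$.
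\end{proposition}

\subsection{Bubbles which lie on other bubbles}
Let $u_n$ solve \eqref{ya}. We call a finite family $\cB$ of bubbles {\em saturated} if, for each $(\xi,\mu)\in\cB$ and each $R$, there are $A$ and $C$ such that $\hat u:=\mu^mu(\exp_\xi(\mu\,\cdot))$ satisfies
\begin{equation}\label{sat}
\int_{B_R\cap\{\hat u>A\}}\hat u^p\le C\sum\Big(\frac{\mu'}\mu\Big)^m.
\end{equation}
The sum is over the members $(\xi',\mu')$ of $\cB$ which lie on $(\xi,\mu)$. The following lemma is proved in the Appendix by standard blow-up arguments.

\begin{lemma}\label{families}
\begin{itemize}
\item[(a)] Let $\xi_0$ be an isolated blow-up point and let $k_0\ge1$. Along a subsequence there is a saturated tower at $\xi_0$, of height $1\le k\le k_0$, such that either $k=k_0$ or the energy identity in Theorem \ref{upper}(a) holds.
\item[(b)] If the energy is bounded and there is a tower of height $k$, then along a subsequence there is a saturated family containing a tower of height $k$.
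\end{itemize}
\end{lemma}

A {\em chart adapted to} a bubble $(\xi,\mu)$ is a sequence of coordinate systems on a fixed ball of $\R^N$ with three properties: they and their inverses are bounded in every $C^l$; the origin is at distance $O(\mu)$ from $\xi$; and $g$ is conformal to $e^h$, where $\tr h=0$ and $h(0)=0$. By conformal covariance we regard $u$ as a solution for the metric $e^h$. Then $\mu^mu(\mu\,\cdot)$ converges off a finite set to a bubble $U$, which need not be centred at the origin. Let $H_a$ be the term of degree $a$ in the Taylor expansion of $h$ at $0$. It depends on $n$. With $D$ as in \eqref{dD}, set
$$\omega:=\sum_{a=1}^D|H_a|\mu^a+\mu^{m/2}.$$

\begin{lemma}\label{key}
Let $\cB$ be saturated and let $(\xi,\mu)\in\cB$ lie on $(\xi'',\mu'')\in\cB$. Then, in any chart adapted to $(\xi,\mu)$,
\begin{equation}\label{inter}
(\mu/\mu'')^m\le C\omega^2.
\end{equation}
Moreover $H:=\lim\omega^{-1}\sum_{a=1}^D\mu^aH_a$ is not zero, and $\cP(H;U)\le0$.
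\end{lemma}

\begin{proof}
We use induction on the number of members of $\cB$ which lie on $(\xi,\mu)$.

{\it Step 1: the smaller bubbles are negligible.} Let $(\xi',\mu')\in\cB$ lie on $(\xi,\mu)$, and let $y=O(\mu)$ be the coordinate of $\xi'$. The substitution $x\mapsto y+e^{-h(y)/2}x$ gives a chart adapted to $(\xi',\mu')$. Since $D+1\ge m/2$, Taylor's formula gives $|\nabla^ah(y)|\le C\omega\mu^{-a}$ for $1\le a\le D$. The Taylor terms in the new chart obey the same bounds. So the quantity $\omega'$ attached to $(\xi',\mu')$ in this chart satisfies
$$\omega'\le C\frac{\mu'}\mu\,\omega+(\mu')^{m/2}=o(\omega).$$
The induction hypothesis applies to $(\xi',\mu')$ and yields
\begin{equation}\label{children}
(\mu'/\mu)^m=o(\omega^2).
\end{equation}

{\it Step 2: localization.} Choose $r=r_n\to0$ with $\mu''=o(r)$, and put
$$\tilde h(x):=\zeta\Big(\frac{\mu x}{2r}\Big)h(\mu x),\qquad \tilde u(x):=\zeta\Big(\frac{\mu x}r\Big)\mu^mu(\mu x).$$
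We have $[\tilde h]\le Cr$. Taylor's formula and $D<m/2\le D+1$ give the rest of (H1).

The function $v:=r^mu(r\,\cdot)$ solves \eqref{ya} on $B_4$ for a metric which tends to the flat one. Testing with a high power of a cut-off function and using H\"older's inequality, we get $\int_{B_3}v^p\le C$. Interior estimates then give $\|v\|_{W^{1,1}(B_2)}\le C$. The error $f=L_{e^{\tilde h}}\tilde u-\kappa\tilde u^p$ is supported where $r/\mu\le|x|\le2r/\mu$. By scaling,
$$\int|f|U\le C\Big(\frac\mu r\Big)^m\int_{B_2}\big(v+|\nabla v|+v^p\big)\le C\Big(\frac\mu r\Big)^m.$$
With \eqref{sat} and \eqref{children}, this shows that (H2) holds with $e=(\mu/r)^m+o(\omega^2)$.

{\it Step 3: the larger bubble.} Put $\varrho:=\mu''/\mu$. Because $(\xi'',\mu'')$ is a bubble, there is a ball of radius $c\varrho$, contained in $\{c\varrho\le|x|\le C\varrho\}$, on which $\tilde u\ge c\varrho^{-m}$. On this ball $U$ is comparable to $\varrho^{-2m}$. So \eqref{flux} gives
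$$c\varrho^{-m}\le C\big(\omega^2+(\mu/r)^m\big).$$
Since $(\mu/r)^m=o(\varrho^{-m})$, we obtain \eqref{inter} and $(\mu/r)^m=o(\omega^2)$. In particular $\mu^{m/2}=o(\omega)$, so that $\tilde h/\omega\to H\ne0$. Also $e=o(\omega^2)$, and Proposition \ref{balance} gives $\cP(H;U)\le0$.
\end{proof}

\subsection{Counting degrees: proof of Theorem \ref{upper}}

\begin{proof}[{\bf Proof of Theorem \ref{upper}}]
By Lemma \ref{families}, with $k_0=K(N)+1$, it is enough to consider a tower $(\xi_j,\mu_j)_{1\le j\le k}$ inside a saturated family and to prove that $k\le K(N)$. Here $\mu_{j+1}=o(\mu_j)$. Assume that $k\ge2$.

Take conformal normal coordinates at $\xi_k$, in which $\det g=1+O(|x|^N)$ (see \cite[Theorem 5.1]{lp}; the bounds are uniform in the base point). Divide the metric by $(\det g)^{1/N}$. The resulting chart is adapted to all the bubbles of the tower, and $H_a\in\cV_a$ for $a\le D$. For $2\le j\le k$, Lemma \ref{key} gives bubbles $U^{(j)}$ and tensors $H^{(j)}$ with
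$$0\ne H^{(j)}\in\cV_{\le D},\qquad \cP(H^{(j)};U^{(j)})\le0.$$
Let $a_j^-$ and $a_j^+$ be the lowest and the highest degree occurring in $H^{(j)}$.

The bubble $U^{(k)}$ is centred at the origin. If $N\le29$, then $D\le5$, or $D=6$ and $N\ge27$, so we contradict Proposition \ref{algebra}(ii). Hence $N\ge30$, and the same proposition gives $a_k^+\ge d$.

By Proposition \ref{algebra}(i) no $H^{(j)}$ is homogeneous, so $a_j^+\ge a_j^-+1$.

Finally let $2\le j<k$, and put $a=a_{j+1}^+$ and $b=a_j^-$. The term $H_a$ is dominant at the scale $\mu_{j+1}$, and $H_b$ is dominant at the scale $\mu_j$. Thus both are nonzero and
$$|H_b|\mu_{j+1}^b\le C|H_a|\mu_{j+1}^a,\qquad |H_a|\mu_j^a\le C|H_b|\mu_j^b.$$
Multiplying, we find $(\mu_j/\mu_{j+1})^{a-b}\le C$. Hence $a_j^-\ge a_{j+1}^+$.

These inequalities give $D\ge a_2^+\ge d+k-2$, that is $k\le D-d+2=K(N)$.
\end{proof}

\section{The ansatz}\label{sec4}

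In this section and the next one $N\ge30$ and $1\le k\le K(N)$. Thus
\begin{equation}\label{room}
2(d+k-2)<m\qquad\hbox{and}\qquad d+k-1<m.
\end{equation}

\subsection{Axial tensors}
Write $x=(y,s)\in\R^{N-1}\times\R$. We call $\{y=0\}$ the axis, and $\mathbf e:=(0,1)$. Fix a nonzero algebraic Weyl tensor $\mathsf W$ on $\R^{N-1}$. Put $T_{ij}(y):=\mathsf W_{iajb}y_ay_b$, with $T_{ij}=0$ if $i$ or $j$ equals $N$. The entries of $T$ are harmonic, and $\tr T=0$, $\dv T=0$, $Ty=0$.

A tensor of the form $h=F(|y|^2,s)T(y)$ will be called {\em axial}. It is even in $y$, trace-free and divergence-free, and it annihilates the gradient of every function $v(|y|,s)$. So for $g=e^h$, with $|h|\le1$,
\begin{equation}\label{axial}
\Delta_gv=\Delta v\quad\hbox{if } v=v(|y|,s),\qquad |R_g|\le C\big(|h||\nabla^2h|+|\nabla h|^2\big),
\end{equation}
and the quadratic part of $R_g$ is $-\frac14|\nabla h|^2$. If $H$ is an axial polynomial of degree less than $m$ and $U$ is centred on the axis, then $L_1[H]U=0$ and
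\begin{equation}\label{Phiaxial}
\Phi(H;U)=\frac\beta4\int|\nabla H|^2U^2.
\end{equation}

The next lemma, proved in the Appendix, says that the form $\cP$ takes a negative value in degree at most $d$ even on tensors which do not depend on $s$.

\begin{lemma}\label{seed}
There are an axial polynomial $P=P(y)$ of degree at most $d$ and a number $\tau_0\in(0,1)$ such that $\Psi(\tau):=\Phi(P;U_{\tau,0})$ satisfies $\Psi>0$ on $(0,\infty)$ and $\Psi'(\tau_0)>0>\Psi'(1)$.
\end{lemma}

Put $P(y;\sigma):=\sigma^dP(y/\sigma)$. This is a polynomial in $y$ and $\sigma^2$, homogeneous of degree $d$ in $(y,\sigma)$.

\subsection{The limit problems}
Define
\begin{align*}
\varphi_j(s)&:=(1-s)s^{k-1-j},&\sigma_j(s)&:=s,&\cR_j&:=[\tfrac12,1-\tfrac1N]\times[\tau_0,1]\quad(1\le j<k),\\
\varphi_k(s)&:=1,&\sigma_k(s)&:=\sqrt{1+s^2},&\cR_k&:=[-1,1]\times[\tau_0,1].
\end{align*}
For a parameter $\lambda\in(0,\frac14)$ and for $(b,\tau)\in\cR_j$, set
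$$H^{(j)}:=\varphi_j(s)\,P(y;\lambda\sigma_j(s)),\qquad F_j(b,\tau):=\Phi\big(H^{(j)};U_{\lambda\tau\sigma_j(b),\,b\mathbf e}\big).$$
Each $H^{(j)}$ is an axial polynomial of degree at most $d+k-j<m$.

\begin{lemma}\label{signs}
If $\lambda$ is small, $\partial_bF_j$ is positive on one of the two sides $\{b=const\}$ of $\cR_j$ and negative on the other. The same holds for $\partial_\tau F_j$ on the two sides $\{\tau=const\}$.
\end{lemma}

\begin{proof}
Substitute $x\mapsto b\mathbf e+\lambda\sigma_j(b)x$. Then $F_j=(\lambda\sigma_j(b))^{2d}\,\Phi(\tilde H;U_{\tau,0})$, where
$$\tilde H=\varphi_j\big(b+\lambda\sigma_j(b)s\big)\,P\Big(y;\frac{\sigma_j(b+\lambda\sigma_j(b)s)}{\sigma_j(b)}\Big).$$
The coefficients of the polynomial $\tilde H$ are smooth in $(\lambda,b)$, and $\tilde H=\varphi_j(b)P$ when $\lambda=0$. Hence
$$\lambda^{-2d}F_j\to\big(\varphi_j(b)\sigma_j(b)^d\big)^2\Psi(\tau)\quad\hbox{in } C^1(\cR_j)\ \hbox{ as }\lambda\to0.$$
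The claim about $\tau$ follows from Lemma \ref{seed}. For $j<k$ we have $\varphi_j\sigma_j^d=(1-b)b^l$ with $4\le l\le D$, and the derivative of this function changes sign at $l/(l+1)\in(\frac12,1-\frac1N)$. For $j=k$ we have $\varphi_k\sigma_k^d=(1+b^2)^{d/2}$, whose derivative changes sign at $0$.
\end{proof}

We fix such a $\lambda$. From now on constants may depend on it.

\subsection{The metric}
Let $\theta>0$ be small. For $n\ge1$ put $q_n:=2^{-n}\mathbf e$, $r_n:=2^{-n-3}$ and $\theta_n:=\theta\,2^{-n^2}$. We choose scales $\rho_1,\dots,\rho_k$, which depend on $n$ and $\theta$. With
$$\rho_0:=r_n,\qquad \omega_j:=\theta_n\,\rho_1\cdots\rho_{j-1}\,\rho_j^{\,d+k-j},$$
we require
\begin{equation}\label{scales}
\rho_j\le\frac{\rho_{j-1}}n\quad(j\ge1),\qquad \Big(\frac{\rho_1}{\rho_0}\Big)^{2m}\le\frac{\omega_1^2}n,\qquad \Big(\frac{\rho_j}{\rho_{j-1}}\Big)^m\le\frac{\omega_j^2}n\quad(j\ge2).
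\end{equation}
By \eqref{room}, these conditions hold if each $\rho_j$ is small enough in terms of the previous ones. This is where $k\le K(N)$ is needed. Note that $\omega_{j+1}\le\omega_j$. Define
$$\Pi_n(y,s):=\theta_n\prod_{j=1}^{k-1}(\rho_j-s)\cdot P\Big(y;\lambda\sqrt{s^2+\rho_k^2}\Big).$$
By the homogeneity of $P$, and in the sense of convergence of coefficients,
\begin{equation}\label{limits}
\omega_j^{-1}\,\Pi_n(\rho_jx)\to\pm H^{(j)}(x)\qquad\hbox{as } n\to\infty,\ \hbox{ for } 1\le j\le k.
\end{equation}
Our metric is
$$g:=e^h,\qquad h(x):=\sum_{n\ge1}\zeta\Big(\frac{x-q_n}{r_n}\Big)\Pi_n(x-q_n).$$
The terms are axial and have disjoint supports in $B_1$. The $C^l$ norm of the $n$-th term is at most $C_l\theta_nr_n^{-l}$. So $h$ is smooth and $\|h\|_{C^l}\le C_l\theta$. Since $h$ vanishes to second order on the axis,
\begin{equation}\label{hsmall}
|\nabla^ih(x)|\le C\theta|x-q_n|^{2-i}\qquad\hbox{for } i=0,1,2\hbox{ and all } n.
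\end{equation}

\subsection{The tower}
For $\mathbf z=(b_j,\tau_j)_{1\le j\le k}\in\cR:=\cR_1\times\dots\times\cR_k$ put
$$\xi_j:=q_n+\rho_jb_j\mathbf e,\qquad \mu_j:=\rho_j\lambda\tau_j\sigma_j(b_j),\qquad U_j:=U_{\mu_j,\xi_j},\qquad W:=\sum_{j=1}^kU_j.$$
Each $U_j$ is comparable to $\rho_j^m(\rho_j+|x-q_n|)^{-2m}$. The functions $Z_{j1}:=\partial_{b_j}U_j$ and $Z_{j2}:=\partial_{\tau_j}U_j$ form a basis of the part of the kernel at $U_j$ which is even in $y$. We also put $\chi_j:=\mu_j^{-2}\zeta((x-\xi_j)/\mu_j)$. Since $\lambda<\frac14$, we have $W\le CU_j$ on the support of $\chi_j$.

\section{The Ljapunov-Schmidt procedure}\label{sec5}

The two propositions of this section are proved in the Appendix.

\subsection{The remainder term}

\begin{proposition}\label{remainder}
For every small $\delta>0$ there is $\theta_0>0$ with the following property. If $\theta\le\theta_0$, $n$ is large and $\mathbf z\in\cR$, there are a $C^2$ function $w$, even in $y$, and numbers $c_{j\alpha}$ such that $u:=W+w$ solves
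\begin{equation}\label{proj}
L_gu=\kappa u^p+\sum_{j=1}^k\sum_{\alpha=1}^2c_{j\alpha}\chi_jZ_{j\alpha}\quad\hbox{in }\R^N,
\end{equation}
and
$$|w|\le\delta W,\qquad |c_{j\alpha}|\le\delta,\qquad \int\chi_jZ_{j\alpha}w=0.$$
The numbers $c_{j\alpha}$ depend continuously on $\mathbf z$.
\end{proposition}

\subsection{The reduced problem: proof of Theorem \ref{exist}}
Define $\Gamma_j(\mathbf z)\in\R^2$ by
$$\Gamma_{j\alpha}:=\sum_{\alpha'=1}^2c_{j\alpha'}\int\chi_jZ_{j\alpha'}Z_{j\alpha}.$$
It vanishes if and only if $c_{j1}=c_{j2}=0$. The rough bound $|w|\le\delta W$ is enough to compute each $\Gamma_j$ at its own order.

\begin{proposition}\label{reduced}
There is $C$, independent of the small numbers $\delta$ and $\theta$, such that for $1\le j\le k$
$$\limsup_{n\to\infty}\ \sup_{\mathbf z\in\cR}\big|2\omega_j^{-2}\Gamma_j(\mathbf z)+\nabla F_j(b_j,\tau_j)\big|\le C(\delta+\theta).$$
\end{proposition}

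\begin{proof}[{\bf Proof of Theorem \ref{exist}}]
Fix $\delta$ small and then $\theta$ small. By Lemma \ref{signs} and Proposition \ref{reduced}, for large $n$ each component of $(\Gamma_1,\dots,\Gamma_k)$ has opposite signs on the corresponding pair of faces of the box $\cR$. The Poincar\'e--Miranda theorem gives a zero. So we obtain solutions of $L_gu_n=\kappa u_n^p$ on $\R^N$ with
$$\tfrac12W\le u_n\le2W.$$

Rescaled at $(\xi_j,\mu_j)$, a subsequence of $u_n$ converges off at most one point to a solution lying between $\frac12U_{1,0}$ and $2U_{1,0}$. The singularity is removable, so the limit is a bubble. Since $|\xi_j-\xi_{j+1}|\le C\mu_j$ and $\mu_{j+1}=o(\mu_j)$, we get a tower of height $k$. The bound $u_n^{p+1}\le C\sum U_j^{p+1}$ shows that there is no other energy, so $\int u_n^{p+1}\to kE_N$.

By stereographic projection, $4\jx^{-4}e^h$ is a smooth metric on $\Sp^N$, which tends to the round one in $C^\infty$ as $\theta\to0$. The functions $2^{-m}\jx^{2m}u_n$ solve \eqref{ya} for this metric. They are bounded near the pole, so they extend smoothly. They tend to zero away from $x=0$. Their maximum points $x_n$ satisfy $|x_n-q_n|\le C\rho_k$, and hence
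$$u_n(x)\le C\sum_j\rho_j^m\big(\rho_j+|x-x_n|\big)^{-2m}\le C|x-x_n|^{-m}.$$
So $0$ is the only blow-up point, and it is isolated.
\end{proof}

\section{Appendix}

We start with a linear estimate which is used for both theorems. Let $U$ be a bubble, let $\chi\ge0$ be a nonzero smooth function with compact support, and put
$$\|\phi\|_\sharp:=\sup_{R\ge1}\Big(R^{-N}\int_{B_R}|\phi|^{\frac N{N-1}}\Big)^{\frac{N-1}N}.$$
The function $|\cdot-x'|^{2-N}$ has norm at most $C\langle x'\rangle^{2-N}$. Hence
\begin{equation}\label{conv}
\big\||x|^{2-N}*F\big\|_\sharp\le C\int|F|U.
\end{equation}
Let $g=e^h$, where $h$ is smooth, trace-free and compactly supported, and $[h]\le1$. For $Z\in\{U,Z_0,\dots,Z_N\}$ we have $|(L_g+\Delta)Z|+|R_g|U\le C\eta_h\jx^{-N}$, and so
\begin{equation}\label{pert}
\int|\phi|\big(|(L_g+\Delta)Z|+|R_g|U\big)\le C[h]\,\|\phi\|_\sharp.
\end{equation}
The operator $-\Delta_g$ is uniformly elliptic and in divergence form. By \cite{lsw}, its Green function on $\R^N$ is at most $C|x-x'|^{2-N}$.

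\begin{lemma}\label{linear}
Let $[h]$ be small enough. If $\phi\in C^2(\R^N)$, $\phi=O(U)$, and $(L_g-\kappa pU^{p-1})\phi=f+\chi Z$ for some $Z\in\cK$, then
$$\|\phi\|_\sharp\le C\int|f|U+C\sum_{i=0}^N\Big|\int\chi Z_i\phi\Big|.$$
\end{lemma}

\begin{proof}
If not, there is a sequence with $\|\phi_n\|_\sharp=1$ along which $[h_n]$, $\int|f_n|U$ and $\int\chi Z_i\phi_n$ tend to zero. Testing with the $Z_i$ and using \eqref{pert}, we see that the corresponding elements $Z$ tend to zero. So $-\Delta_{g_n}\phi_n=\kappa pU^{p-1}\phi_n+F_n$ with $\int|F_n|U\to0$. By Green's formula,
$$|\phi_n|\le C|x|^{2-N}*\big(U^{p-1}|\phi_n|+|F_n|\big).$$
Now \eqref{conv} gives $\int U^p|\phi_n|\ge c>0$. The sequence is bounded in $W^{1,1}_{loc}$, and $\int_{|x|>R}U^p|\phi_n|\le CR^{-2}$. So a subsequence converges in $L^1(U^pdx)$ to some $\phi\ne0$ with
$$\cS\phi=0,\qquad \|\phi\|_\sharp\le1,\qquad |\phi|\le C|x|^{2-N}*(U^{p-1}|\phi|).$$
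The first two properties and interior estimates on dyadic annuli show that $\phi$ is bounded. Iterating the third gives $\phi=O(U)$. Thus $\phi\in\cK$. Since $\phi$ is orthogonal to $\chi\cK$, we get $\phi=0$, a contradiction.
\end{proof}

We shall also use the following identity. For a nonnegative $C^2$ function $u=O(U)$, put
$$\phi:=u-U,\qquad \cN:=\kappa\big(u^p-U^p-pU^{p-1}\phi\big),\qquad Q:=\int\cN U.$$
By convexity $\cN\ge0$. If $L_gu=\kappa u^p+f$, then
\begin{equation}\label{phieq}
(L_g-\kappa pU^{p-1})\phi=\cN+f-(L_g+\Delta)U.
\end{equation}
Testing with $Z\in\cK$ gives
\begin{equation}\label{test}
\int u\,(L_g+\Delta)Z=\int\cN Z+\int fZ.
\end{equation}

\begin{proof}[{\bf Proof of Proposition \ref{balance}}]
We omit the index $n$ and write $g=e^h$. Take $\chi$ with support disjoint from $S$. By the implicit function theorem there are $(\mu,y)\to(1,0)$ such that $\mu^mu(y+\mu\,\cdot)-U$ is orthogonal to $\chi\cK$. This change of variables preserves $H$ and the hypotheses, with a larger $A$. So we may assume that $\phi\perp\chi\cK$, provided that we prove \eqref{flux} with $2U$ in place of $3U$. Since $\cN\ge cu^p$ where $u\ge2U$, it suffices to show that $Q\le C(\omega^2+e)$. We take $A>1+\max U$. Then (H2) holds for all large $R$, and we take $R$ so large that $Z_0\ge cU$ outside $B_R$.

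{\it Step 1: splitting the remainder.} The map $(\phi,Z)\mapsto\cS\phi-\chi Z$ is an isomorphism from $\{\phi\in\mathcal D^{1,2}:\phi\perp\chi\cK\}\times\cK$ onto the dual of $\mathcal D^{1,2}$. By Hardy's inequality $L_g+\Delta\to0$ in operator norm. So there is $\phi_1\in\mathcal D^{1,2}$, orthogonal to $\chi\cK$, with
$$(L_g-\kappa pU^{p-1})\phi_1+(L_g+\Delta)U\in\chi\cK.$$
By (H1) and dominated convergence, $\omega^{-1}(L_g+\Delta)U\to L_1[H]U$ in $L^{2N/(N+2)}$, and the same holds with $Z_0$ in place of $U$. Using \eqref{first} we deduce that
$$\phi_1/\omega\to\psi\ \hbox{ in }\mathcal D^{1,2},\qquad \cS\psi=-L_1[H]U.$$
Elliptic estimates give $\phi_1\to0$ locally uniformly. For each $n$ we have $\cS\phi_1=0$ near infinity, so a Kelvin transform shows that $\phi_1=O(U)$. By \eqref{phieq} and Lemma \ref{linear}, the function $\phi_2:=\phi-\phi_1$ satisfies
\begin{equation}\label{phi2}
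\|\phi_2\|_\sharp\le C(Q+e).
\end{equation}

{\it Step 2: testing with $Z_0$.} Insert $u=U+\phi_1+\phi_2$ in \eqref{test}. In the term containing $U$, the part which is linear in $h$ vanishes by \eqref{first}. The rest of the integrand is at most $C\eta_h^2\jx^{-2}U^2\le C\omega^2\jx^{-N-m}$, so dominated convergence applies. The term containing $\phi_2$ is $o(Q+e)$ by \eqref{pert} and \eqref{phi2}. Hence
\begin{equation}\label{tested}
\int\cN Z_0=\omega^2\Big(\int UL_2[H]Z_0+\int\psi L_1[H]Z_0+o(1)\Big)+o(Q)+O(e).
\end{equation}

{\it Step 3: the core.} Let $\Omega:=B_R\cap\{u\le A\}$. The function $\phi_2\mathbf 1_\Omega$ is bounded and tends to zero almost everywhere, hence in $L^N$. By H\"older's inequality and \eqref{phi2},
\begin{equation}\label{core}
\int_\Omega\phi_2^2=o(Q+e).
\end{equation}
We have $\cN\le C\phi^2$ on $\Omega$ and $\cN\le\kappa u^p$ on $B_R\setminus\Omega$. So $\int_{B_R}\cN\le C(\omega^2+e)+o(Q)$. Since $\cN\ge0$, and $Z_0\ge cU$ outside $B_R$,
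$$cQ\le\int\cN Z_0+C\int_{B_R}\cN\le C(\omega^2+e)+o(Q).$$
This proves $Q\le C(\omega^2+e)$.

Now let $e=o(\omega^2)$. By \eqref{core}, $\mathbf 1_\Omega\,\phi/\omega\to\psi$ in $L^2(B_R)$. On $\Omega$ we have $\cN=a\phi^2$, where $a$ is bounded and tends to $\frac12\kappa p(p-1)U^{p-2}$ almost everywhere. Therefore
$$\liminf\,\omega^{-2}\int\cN Z_0\ge\lim\,\omega^{-2}\int_{B_R}\cN Z_0=\frac{\kappa p(p-1)}2\int_{B_R}U^{p-2}Z_0\psi^2.$$
Let $R\to\infty$. By \eqref{tested} and \eqref{Pformula} we conclude that $\cP(H;U)\le0$.
\end{proof}

\begin{proof}[{\bf Proof of Lemma \ref{families}}]
{\it Proof of (a).} Use normal coordinates at $x_n$, and put $\Theta(r):=r^m\max_{|x|=r}u$. By hypothesis $\Theta\le C$. Let $\gamma:=m-\frac14>0$. There are small $\delta,r_0>0$ such that $|x|^{-m\pm\gamma}$ are positive supersolutions of $L_g-\kappa u^{p-1}$ wherever $|x|\le r_0$ and $\Theta\le\delta$. By the maximum principle, if $\Theta\le\delta$ on $[a,b]\subset[0,r_0]$, then
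\begin{equation}\label{neck}
\Theta(r)\le\delta\big((a/r)^\gamma+(r/b)^\gamma\big)\qquad\hbox{for } a<r<b.
\end{equation}

We define radii inductively, starting from $a_0=0$. Let $b_j$ be the first radius after $a_{j-1}$ at which $\Theta=\delta$, or $b_j=r_0$ if there is none in $(a_{j-1},r_0]$. If $b_j\ge c>0$ along a subsequence, we stop. This does not happen for $j=1$: otherwise $u\le C|x|^{-1/4}$ by \eqref{neck}, and $u$ would be bounded near $0$ by Green's formula.

Suppose that $b_j\to0$ and $\varrho:=a_{j-1}/b_j\to0$. Then $v_n:=b_j^mu(b_j\,\cdot)$ converges in $C^2_{loc}(\R^N\setminus\{0\})$ to a nonzero solution $v$. By \eqref{neck}, $v\le\delta|x|^{-1/4}$ in $B_1$. So the singularity is removable and $v$ is a bubble. Choose $A_j>1$ such that $|x|^mv<\delta/2$ for $|x|\ge A_j$, and put $a_j:=A_jb_j$. The local convergence implies $a_j/b_{j+1}\to0$, so the induction can continue.

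The bubbles found in this way form a tower, listed here from the inside out. In $B_1$, the bounds $\Theta\le C$ and \eqref{neck} give
$$v_n\le C\min\{|x|^{-m},\varrho^\gamma|x|^{-m-\gamma}\}+C|x|^{-1/4}.$$
We insert this in Green's formula on $B_1$. Since $p/4<2$ and $p(m+\gamma)>N$, we obtain
$$v_n\le C+C\min\{|x|^{-m},\varrho^m|x|^{-2m}\}.$$
Thus $\int_{B_R\cap\{v_n>A\}}v_n^p\le C\varrho^m$ for large $A$, which is \eqref{sat}. So the tower is saturated at each stage. Either it reaches height $k_0$, or the process stops earlier. In the second case \eqref{neck} shows that the regions $a_{j-1}<|x|<b_j$ carry no further energy, and the energy identity follows.

{\it Proof of (b).} The operator $L_g$ is coercive, because \eqref{ya} has a solution. We use the pointwise theory of Druet, Hebey and Robert \cite{dhr}. It says that a blowing-up sequence with bounded energy has, along a subsequence, finitely many pairs $(\xi_i,\mu_i)$ with $\mu_i\to0$ such that
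$$\frac{\mu_i}{\mu_j}+\frac{\mu_j}{\mu_i}+\frac{d_g(\xi_i,\xi_j)^2}{\mu_i\mu_j}\to\infty\quad(i\ne j),\qquad \frac1C\sum_i\mathcal U_i\le u\le C\Big(1+\sum_i\mathcal U_i\Big),$$
where $\mathcal U_i:=\mu_i^m(\mu_i^2+d_g(\cdot,\xi_i)^2)^{-m}$.

Rescale at $(\xi_i,\mu_i)$. For $j\ne i$, the term $\mathcal U_j$ tends to zero locally uniformly, unless $\mu_j=o(\mu_i)$ and $d_g(\xi_i,\xi_j)=O(\mu_i)$. In that case it tends to zero off one point, and the integral of its $p$-th power is $O((\mu_j/\mu_i)^m)$. So the rescaled solutions converge off a finite set to a bounded positive solution, that is to a bubble, and \eqref{sat} holds. After a bounded adjustment of the parameters, the pairs $(\xi_i,\mu_i)$ form a saturated family. Finally, every bubble $(\xi,\mu)$ of the sequence satisfies $C^{-1}\le\mu/\mu_i\le C$ and $d_g(\xi,\xi_i)\le C\mu$ for some $i$. Otherwise the upper bound would force its profile to vanish. So the given tower corresponds to a tower of the same height in the family.
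\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{algebra} and Lemma \ref{seed}}]
{\it Step 1: invariance.} Let
$$J(g,u):=\int\Big(|\nabla u|_g^2+\beta R_gu^2-\frac{2\kappa}{p+1}u^{p+1}\Big)dv_g.$$
Since $U^{4/(N-2)}dx^2$ is Einstein, $(dx^2,U)$ is a critical point of $J$ in both variables. The number $-\Phi(H;U)$ is the critical value, with respect to $\psi$, of the second-order term of $J$ in the direction $(H,\psi)$. This defines $\Phi$ for tensors with any trace, and it can be computed along any path with the given tangent vector. As $J$ is invariant under diffeomorphisms and conformal changes, $\Phi$ does not change if we add to $H$ a Lie derivative of $dx^2$ or a multiple of $dx^2$ by a function. This is clear for variations with compact support. By cut-off it extends to finite sums of homogeneous tensors with degrees in $[0,m)$, because the second-order term is continuous for the norm whose square is $\int(|\nabla H|^2+|x|^{-2}|H|^2)U^2+\int|\nabla\psi|^2$.

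In the Fischer inner product on polynomials, $\partial_i$ is adjoint to multiplication by $x_i$. So $\cV_a$ is the orthogonal complement of the trace-free Lie derivatives of degree $a$. Hence, for $0\ne H\in\cV_{\le l}$, any translate of $H$ is equivalent to an element of $\cV_{\le l}$ with the same top-degree part. With a dilation, this reduces Proposition \ref{algebra} to the case $U=U_{1,0}$.

{\it Step 2: separation of variables.} An element of $\cV_a$ is $|x|^a$ times a trace-free symmetric tensor on $\Sp^{N-1}$. These tensors split into pairwise inequivalent, absolutely irreducible $O(N)$-modules (see \cite{ro} and the appendix of \cite{kms}). There are three for each $\ell\ge2$, built from harmonic homogeneous polynomials of degree $\ell$:
\begin{itemize}
\item tensor type: restrictions of trace-free, divergence-free tensors $T$ with $Tx=0$;
\item vector type: $\mathcal L_Xg_{\Sp}$, where $\dv X=0$ and $x\cdot X=0$;
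\item scalar type: $\nabla^2_{\Sp}Y+\nu Yg_{\Sp}$, where $\nu:=\Lambda/(N-1)>1$ and $\Lambda:=\ell(\ell+N-2)$.
\end{itemize}
Write them in cartesian components on the unit sphere. Their top-degree terms are nonzero multiples of $T$, $\ x\otimes X+X\otimes x$ and $Yx\otimes x$, and these are not divisible by $|x|^2$. So the three types can occur in $\cV_a$ only if $a-\ell$, $a-\ell-1$ and $a-\ell-2$, respectively, is even and nonnegative.

By Schur's lemma, $\Phi$ splits into one matrix $(G_{ab})$ for each module, indexed by degrees. By \eqref{euler} the matrix of $\cP$ is $((a+b)G_{ab})$. We pass to the cylinder and put
$$t=\log|x|,\qquad z=\tanh t,\qquad u_0=(2\cosh t)^{-m}.$$
We consider $f(t)=\sum f_ae^{at}$ times a fixed tensor of one type. Below, $\simeq$ means equality up to a positive factor independent of $f$.

In the tensor type $\dv H=0$, so \eqref{Phiaxial} holds and $\Phi\simeq\int(f'^2+\Lambda f^2)u_0^2\,dt$.

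In the vector type we use the metric $dt^2+\Xi_{f(t)}^*g_{\Sp}$, where $\Xi$ is the flow of $X$. It has the standard volume form, and its scalar curvature differs from the standard one by $-\frac14f'^2|\mathcal L_Xg_{\Sp}|^2\circ\Xi_{f(t)}$. So $\Phi\simeq\int f'^2u_0^2\,dt$.

In the scalar type we subtract the Lie derivative of the cylindrical metric along $\frac12(f\nabla_{\Sp}Y-f'Y\partial_t)$, and $\nu fY$ times that metric. What remains is $2qY\,dt^2$, where $q:=\frac12(f''-\nu f)$. The map $f\mapsto q$ multiplies $e^{at}$ by $\frac12(a^2-\nu)>0$, so we may use $q$ as the variable. The metric $(1+qY)^2dt^2+g_{\Sp}$ has scalar curvature $(N-1)(N-2)+2\Lambda qY/(1+qY)$. Let $\int Y^2=1$ and $F:=qu_0$. For $u=u_0+v(t)Y$, the second-order term of $J$ is
$$\int q^2u_0'^2+2v\big(q'u_0'+2qu_0''+m\nu qu_0\big)+vS_+v=\int m^2z^2F^2+2mv\,BF+vS_+v.$$
Here and below
\begin{align*}
S_+&:=-\partial_t^2+\Lambda-3m-2+(m+1)(m+2)z^2,& B&:=-z\partial_t+(m+2)z^2+\nu-2,\\
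S_-&:=-\partial_t^2+\Lambda+m+m(m-1)z^2,& E&:=-z\partial_t+mz^2+\nu.
\end{align*}
Both $S_+$ and $S_-$ are positive, as $\Lambda\ge4m+4$. Using $z'=1-z^2$ and $\Lambda=(2m+1)\nu$, and comparing coefficients, we find
$$S_+E=BS_-,\qquad B^*E=z^2S_-+\nu(\nu-1).$$
Therefore
\begin{equation}\label{scalar}
\Phi\simeq\int BF\,S_+^{-1}BF-z^2F^2=\nu(\nu-1)\int F\,S_-^{-1}F.
\end{equation}
In all three types $\Phi$ is positive definite. This proves Proposition \ref{algebra}(i).

{\it Step 3: the blocks of size two.} A block containing a single degree is positive for $\cP$. This settles the case $l\le3$. In degrees at most $6$ the other blocks are
$$\hbox{tensor: }\{2,4,6\},\ \{3,5\},\ \{4,6\};\qquad\hbox{vector: }\{3,5\},\ \{4,6\};\qquad\hbox{scalar, }\ell=2\hbox{: }\{4,6\}.$$
A block $\{a,a+2\}$ is positive for $\cP$ if and only if
\begin{equation}\label{two}
\frac{G_{aa}\,G_{a+2,a+2}}{G_{a,a+2}^2}>1+\frac1{a(a+2)}.
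\end{equation}
We use the fact that $\int e^{ct}\sech^\sigma t\,dt$ is multiplied by $(\sigma+c)/(\sigma-2-c)$ when $c$ is replaced by $c+2$.

In the tensor and vector types $G_{ab}\simeq(ab+\Lambda')\int e^{(a+b)t}\sech^{2m}t\,dt$, where $\Lambda'$ is $\Lambda$ or $0$. By the Cauchy--Schwarz inequality for the first factor, the left side of \eqref{two} is at least
$$1+\frac{2m-1}{(m+a)(m-a-2)}.$$
This gives \eqref{two} if $m<2(a+1)^2$, and so for $a\ge3$ and $N\le51$.

In the scalar type with $\ell=2$ we have
\begin{align*}
S_-(e^{3t}\sech^{m-1}t)&=6(m-1)e^{4t}\sech^mt,\\
S_-(e^{5t}\sech^{m-1}t)&=\big(8(m-2)e^{6t}-2(m+3)e^{4t}\big)\sech^mt.
\end{align*}
Inserting these in \eqref{scalar}, we get for $27\le N\le29$
$$\frac{G_{44}G_{66}}{G_{46}^2}=\frac{m-5}{m-6}\cdot\frac{2m^2+3m-15}{2(m+3)(m-2)}\ge\frac{m-5}{m-6}>\frac{25}{24}.$$

{\it Step 4: the block $\{2,4,6\}$.} We treat it together with Lemma \ref{seed}. Let $N'\in\{N,N-1\}$. Consider the tensors $|y|^{2i-2}T(y)$, $1\le i\le3$, where $y\in\R^{N'}$ and $T$ is of tensor type with $\ell=2$ on $\R^{N'}$. (Only the indices with $2i<m$ are used.) In \eqref{Phiaxial} we first integrate out $s$ if $N'=N-1$, and then use polar coordinates. Up to a positive factor, the matrix of $\cP(\cdot\,;U_{1,0})$ is
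$$(i+j)(2ij+N')\,\gamma_{i+j},\qquad \gamma_l:=\Gamma\Big(\frac{N'}2-1+l\Big)\Gamma(m-l),$$
where $\Gamma$ is Euler's function. Its first entry is positive. The Schur complement of this entry, divided by $\gamma_4$, is
$$\begin{pmatrix}\dfrac{\mathsf a}{2(N-8)}&\dfrac{(N'+6)\,\mathsf b}{(N-8)(N-12)}\\[4mm]
\dfrac{(N'+6)\,\mathsf b}{(N-8)(N-12)}&\dfrac{2(N'+6)\,\mathsf c}{(N-8)(N-10)(N-12)(N-14)}\end{pmatrix},$$
where
\begin{align*}
\mathsf a&=8(N'+8)(N-8)-9(N'+4)(N-10),\\
\mathsf b&=5(N'+12)(N-8)-6(N'+4)(N-12),\\
\mathsf c&=3(N'+8)(N'+18)(N-8)(N-10)-4(N'+4)(N'+6)(N-12)(N-14).
\end{align*}
So the minor of the degrees $\{2,4\}$ has the sign of $\mathsf a$, and the full determinant has the sign of
$$\mathsf d:=(N-12)\,\mathsf a\mathsf c-(N'+6)(N-10)(N-14)\,\mathsf b^2.$$

If $N'=N$, then
$$\mathsf a=-N^2+54N-152,\qquad \mathsf d=-384(N-2)(N^4-45N^3+542N^2-2400N+3456).$$
Thus $\mathsf a>0$ for $N\le51$. For $N=27,28,29$ the quartic equals $-20520$, $-12000$, $-546$, so $\mathsf d>0$. This completes the proof of Proposition \ref{algebra}.

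If $N'=N-1$, then $\mathsf a=-N^2+55N-178$, which is negative for $N\ge52$. With $\varsigma:=N-30$,
$$\mathsf d=-8\big(48\varsigma^5+4858\varsigma^4+184667\varsigma^3+3141843\varsigma^2+20726794\varsigma+11030360\big),$$
which is negative for $N\ge30$. So there is an axial polynomial $P(y)$ of degree at most $d$ with $\Psi'(1)=\cP(P;U_{1,0})<0$. The function $\Psi$ is a polynomial which vanishes at $0$, and by \eqref{Phiaxial} it is positive on $(0,\infty)$. Hence $\Psi'(\tau_0)>0$ for some $\tau_0\in(0,1)$. This proves Lemma \ref{seed}.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{remainder}}]
Let $\mathcal Y$ be the space of continuous functions on $\R^N$, even in $y$, with finite norm $\|w\|_*:=\sup|w|/W$. Let $\mathcal G$ be the Green operator of $-\Delta_g$, and let $U=U_{1,0}$. We use the following fact:
\begin{equation}\label{star}
0\le a_n\le1,\ \ a_n\to0\hbox{ a.e.}\quad\Longrightarrow\quad \sup\ U^{-1}\big(|x|^{2-N}*(a_nU^p)\big)\to0.
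\end{equation}
Indeed, on the sphere this quotient is the integral of $a_n$ against a kernel comparable to $\mathrm{dist}^{2-N}$, and H\"older's inequality applies. In the same way $\mathcal G(W^p)\le CW$.

By \eqref{axial}, it is enough to solve $\mathcal T(w,c)=(\mathcal G\mathcal E(w),0)$ in $\mathcal Y\times\R^{2k}$, where
\begin{align*}
\mathcal T(w,c)&:=\Big(w-\mathcal G\big(\kappa pW^{p-1}w+\textstyle\sum c_{j\alpha}\chi_jZ_{j\alpha}\big),\ \big(\int\chi_jZ_{j\alpha}w\big)_{j,\alpha}\Big),\\
\mathcal E(w)&:=\kappa\big((W+w)^p-W^p-pW^{p-1}w\big)+\kappa\big(W^p-\textstyle\sum U_j^p\big)-\beta R_g(W+w).
\end{align*}

{\it Step 1: $\mathcal T$ is uniformly invertible.} For fixed $n$, the operator $w\mapsto\mathcal G(\mathbf 1_{B_R}W^{p-1}w)$ is compact on $\mathcal Y$, by local estimates and the maximum principle outside a large ball. By \eqref{star} it converges in norm as $R\to\infty$. So $\mathcal T$ is a compact perturbation of the identity, and it suffices to prove a lower bound which is uniform for $\theta$ small, $n$ large and $\mathbf z\in\cR$.

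Suppose instead that $\|w\|_*+|c|=1$ and $\mathcal T(w,c)\to0$ along a sequence with $\theta\to0$ and $n\to\infty$. Let $\tilde w:=\mathcal G(\kappa pW^{p-1}w+\sum c_{j\alpha}\chi_jZ_{j\alpha})$, so that $\|w-\tilde w\|_*\to0$. Rescale at $(\xi_j,\mu_j)$. Off at most one point, $W$ tends to $U$, and a subsequence of $\tilde w$ converges locally uniformly to some $w_j$ with $|w_j|\le U$. The function $w_j$ is even in $y$ and orthogonal to $\zeta\cK$. It solves $\cS w_j=\zeta Z$ in all of $\R^N$, where $Z\in\cK$ is the limit of the rescaled $\sum_\alpha c_{j\alpha}Z_{j\alpha}$. Testing with $Z$ gives $Z=0$, and then $w_j=0$. Thus $c\to0$, and $|w|/W\to0$ almost everywhere at each of the $k$ scales. By \eqref{star},
$$|\tilde w|\le C\sum_j|x|^{2-N}*\Big(\frac{|w|}WU_j^p\Big)+C|c|W=o(1)W,$$
a contradiction.

{\it Step 2: the fixed point.} Looking at the largest bubble at each point, we find
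$$0\le W^p-\sum_jU_j^p\le C\sum_jU_j^p\min\Big\{1,\sum_{i\ne j}U_i/U_j\Big\}.$$
So by \eqref{star} the second term of $\mathcal E$ contributes $o(1)$ to $\|\mathcal G\mathcal E\|_*$ as $n\to\infty$. Next, $|R_g|\le C\theta\mathbf 1_{B_1}$. The function $|x|^{2-N}*(\mathbf 1_{B_1}U_j)$ is at most $C\mu_j^m(\mu_j+|x-\xi_j|)^{4-N}$ in $B_2$ and at most $C\mu_j^m|x|^{2-N}$ outside. Hence it is at most $CU_j$. It follows that, on the ball $\|w\|_*\le\delta\le\frac12$, we have $\|\mathcal G\mathcal E(w)\|_*\le C(\delta^2+\theta)+o(1)$, and $\mathcal G\mathcal E$ has Lipschitz constant at most $C(\delta+\theta)$.

The contraction principle gives a unique solution with $\|w\|_*+|c|\le\delta$. For fixed $n$ the space $\mathcal Y$ does not depend on $\mathbf z$ and the maps are continuous in $\mathbf z$, so the solution is too. Elliptic regularity gives $w\in C^2$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{reduced}}]
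Fix $j$. All estimates are uniform in $\mathbf z$.

{\it Step 1: the interactions and the main term.} By \eqref{scales} and $\omega_{j+1}\le\omega_j$,
$$I:=\sum_{i\ne j}\int U_i^pU_j=\sum_{i\ne j}\int U_iU_j^p\le C\sum_{i\ne j}\min\Big\{\frac{\rho_i}{\rho_j},\frac{\rho_j}{\rho_i}\Big\}^m=o(\omega_j^2).$$
Also by \eqref{scales},
$$\int_{|x-q_n|>r_n}|R_g|U_j^2\le C(\rho_j/r_n)^{2m}=o(\omega_j^2).$$
In $B_{r_n}(q_n)$ we have $h=\Pi_n(\cdot-q_n)$. In the variable $(x-q_n)/\rho_j$, the scalar curvature of the rescaled metric is at most $C\omega_j^2\jx^{2(d+k-1)-2}$ in absolute value there, by \eqref{axial} and \eqref{limits}. Divided by $\omega_j^2$, it converges to $-\frac14|\nabla H^{(j)}|^2$. Since $d+k-1<m$, dominated convergence and \eqref{Phiaxial} give
\begin{equation}\label{main}
\int|R_g|U_j^2\le C\omega_j^2,\qquad \beta\int R_gU_jZ_{j\alpha}=-\frac{\omega_j^2}2\big(\partial_\alpha F_j(b_j,\tau_j)+o(1)\big).
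\end{equation}

{\it Step 2: the remainder at the scale of $U_j$.} Rescale so that $U_j$ becomes $U=U_{1,0}$ and $\chi_j$ becomes $\zeta$. The integrals above do not change. By \eqref{hsmall}, and because the original $h$ is supported in $B_1$, the rescaled tensor satisfies $[h]\le C\theta$. Put $W':=\sum_{i\ne j}U_i$, so that $\phi=u-U=W'+w$.

Where $W'\ge U$ we have $\cN\le C\sum_{i\ne j}U_i^p$. Where $W'\le U$ we have $|\phi|\le W'+2\delta U\le2U$, and so
$$\cN\le CU^{p-2}\phi^2\le CU^{p-1}W'+C\delta U^{p-1}|\phi|.$$
Hence $Q\le CI+C\delta\|\phi\|_\sharp$.

We apply Lemma \ref{linear} to \eqref{phieq}, in which $(L_g+\Delta)U=\beta R_gU$. For $i\ne j$ the terms $c_{i\alpha}\chi_iZ_{i\alpha}$ are bounded by $CU_i^p$, so they contribute $O(I)$. The function $w$ is orthogonal to $\zeta\cK$, by construction and by parity. So $\int\zeta Z_i\phi=\int\zeta Z_iW'=O(I)$. We get $\|\phi\|_\sharp\le C(Q+I+\omega_j^2)$. For small $\delta$ it follows that
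$$\|\phi\|_\sharp\le C\omega_j^2,\qquad Q\le(C\delta+o(1))\,\omega_j^2.$$

{\it Step 3: conclusion.} Use \eqref{test} for the equation \eqref{proj}, with $Z=Z_{j\alpha}$. By \eqref{axial}, $(L_g+\Delta)Z=\beta R_gZ$. With \eqref{pert} we find
$$\Gamma_{j\alpha}=\beta\int R_gUZ_{j\alpha}+O\big(\theta\|\phi\|_\sharp+Q+I\big).$$
The claim follows from \eqref{main} and Step 2.
\end{proof}

\begin{thebibliography}{99}

\bibitem{be} G. Bianchi and H. Egnell, {\it A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{b} S. Brendle, {\it Blow-up phenomena for the Yamabe equation}, J. Amer. Math. Soc. 21 (2008), 951--979.

\bibitem{bm} S. Brendle and F. C. Marques, {\it Blow-up phenomena for the Yamabe equation II}, J. Differential Geom. 81 (2009), 225--250.

\bibitem{cgs} L. Caffarelli, B. Gidas and J. Spruck, {\it Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989), 271--297.

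\bibitem{dhr} O. Druet, E. Hebey and F. Robert, {\it Blow-up theory for elliptic PDEs in Riemannian geometry}, Mathematical Notes 45, Princeton University Press, 2004.

\bibitem{epv} P. Esposito, A. Pistoia and J. V\'etois, {\it The effect of linear perturbations on the Yamabe problem}, Math. Ann. 358 (2014), 511--560.

\bibitem{gl} L. Gong and Y. Y. Li, {\it Conformal metrics of constant scalar curvature with unbounded volumes}, arXiv:2406.06898.

\bibitem{glm} L. Gong, Y. Y. Li and A. Matos, {\it On the sharp vanishing order of the Weyl tensor at a blow-up point for the Yamabe equation in all dimensions}, arXiv:2611.33646.

\bibitem{h1} Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong and L. Zhang, {\it Isolated singularities of solutions to the Yamabe equation in higher dimensions I}, arXiv:2609.28323.

\bibitem{h2} Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong and L. Zhang, {\it Isolated singularities of solutions to the Yamabe equation in higher dimensions II}, arXiv:2610.24703.

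\bibitem{kms} M. A. Khuri, F. C. Marques and R. M. Schoen, {\it A compactness theorem for the Yamabe problem}, J. Differential Geom. 81 (2009), 143--196.

\bibitem{lp} J. M. Lee and T. H. Parker, {\it The Yamabe problem}, Bull. Amer. Math. Soc. 17 (1987), 37--91.

\bibitem{lsw} W. Littman, G. Stampacchia and H. F. Weinberger, {\it Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa 17 (1963), 43--77.

\bibitem{ma} F. C. Marques, {\it Blow-up examples for the Yamabe problem}, Calc. Var. Partial Differential Equations 36 (2009), 377--397.

\bibitem{mpv} F. Morabito, A. Pistoia and G. Vaira, {\it Towering phenomena for the Yamabe equation on symmetric manifolds}, arXiv:1603.01538.

\bibitem{pv} A. Pistoia and G. Vaira, {\it Clustering phenomena for linear perturbation of the Yamabe equation}, in: Partial differential equations arising from physics and geometry, Cambridge University Press, 2019.

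\bibitem{pr} B. Premoselli, {\it Towers of bubbles for Yamabe-type equations and for the Br\'ezis--Nirenberg problem in dimensions $n\ge7$}, arXiv:2009.01515.

\bibitem{ro} M. A. Rubin and C. R. Ord\'o\~nez, {\it Eigenvalues and degeneracies for $n$-dimensional tensor spherical harmonics}, J. Math. Phys. 25 (1984), 2888--2894.

\bibitem{s} R. Schoen, {\it On the number of constant scalar curvature metrics in a conformal class}, in: Differential geometry, Pitman Monogr. Surveys Pure Appl. Math. 52, Longman, 1991, 311--320.

\end{thebibliography}

\end{document}
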